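\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{mythm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\def\ba{\mathbf a}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\fC{\mathfrak C}
\def\fQ{\mathfrak Q}
\def\fk{\mathfrak k}
\def\fm{\mathfrak m}
\def\I{\mathfrak i}
\def\nd{\mathrm d}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\lra{\longrightarrow}
\def\lr#1{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Asymptotic Enumeration of Curves of Every Genus\\ on Complete Intersections}
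\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotics of the number of smooth curves of genus~$g$ and degree $d\ge 2g+1$ on a general complete intersection of fixed codimension, when the expected dimension of the space of such curves is zero and the degrees of the equations grow. For lines on hypersurfaces, this is a formula of Zagier. The leading constant is explicit in genus~0 and~1 and is the volume of a Chow quotient in higher genus. We also show that a general complete intersection of large degrees contains such a curve if and only if the expected dimension is nonnegative. Both results come from a theorem on arbitrary families of curves, which relates the growth of the curve counts to Chow stability.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

Counting the curves of a given genus and degree on a general complete intersection is a classical problem of enumerative geometry. Lines and conics can be counted by Schubert calculus; see \cite{DM} and~\cite{Ka}. In~\cite{ES}, twisted cubics and elliptic quartics are counted by torus localization on explicit parameter spaces. The mirror formulas of \cite{Gi} and~\cite{Zi} give Gromov-Witten invariants of Calabi-Yau hypersurfaces in genus~0 and~1 in all degrees. However, these invariants include degenerate contributions, which become harder to remove as the dimension grows; see~\cite{PZ}. In the appendix to~\cite{GM}, Zagier shows that the number of lines on a general hypersurface of degree $a=2n-5$ in $\P^{n-1}$ is asymptotic to
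\begin{equation}\label{Zagier_e}
\sqrt{27/\pi}\;a^{a-1/2}.
\end{equation}
The growth of the numbers of linear spaces of higher dimension is studied in~\cite{FK}. To our knowledge, no analogue of~\eqref{Zagier_e} has been established for any other type of curve. In this paper, we obtain one for every genus~$g$ and every degree $d\ge 2g+1$. The numbers we consider are counts of actual smooth curves.

We fix a positive integer~$l$. For an $l$-tuple $\ba=(a_1,\ldots,a_l)$ of positive integers, let $X_{\ba}\subset\P^{n-1}$ be a general complex complete intersection with equations of these degrees. Define
$$|\ba|\equiv\sum_{k=1}^l a_k,\qquad
\lr{\ba}_{g,d}\equiv\prod_{k=1}^l a_k^{\,a_kd+1-g},\qquad
\delta_{g,d}\equiv(n-|\ba|)d+(n-l-4)(1-g).$$
The last number is the expected dimension of the space of genus~$g$ degree~$d$ curves in~$X_{\ba}$. We always assume that $a_1,\ldots,a_l\ge a_0$, where $a_0$ is a regularity bound specified in Section~\ref{main_sec}. In Theorems~\ref{count_thm} and~\ref{exist_thm}, it depends only on $g$ and~$d$. The symbol $\sim$ means that the ratio of the two sides tends to~1 as $|\ba|\to\infty$.

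\subsection{Asymptotic formulas and existence of curves}

For $g\ge2$ and $d\ge2g+1$, let $\fQ_{g,d}$ be the GIT quotient by $SL_{d+1-g}$ of the closure of the set of Chow forms of the smooth linearly normal curves of genus~$g$ and degree~$d$ in~$\P^{d-g}$. This is a projective birational model of the universal Picard variety; the closely related Hilbert quotient is studied in~\cite{Ca}. The hyperplane class on the space of Chow forms descends to an ample rational class $\La$ on $\fQ_{g,d}$. Let
$$v_{g,d}\equiv\int_{\fQ_{g,d}}\La^{4g-3}\in\Q^+.$$

\begin{mythm}\label{count_thm}
Fix $g\ge0$ and $d\ge2g+1$. If $\delta_{g,d}=0$, the number $N_{g,d}(X_{\ba})$ of smooth connected curves of genus~$g$ and degree~$d$ on $X_{\ba}$ is finite and
$$\frac{N_{g,d}(X_{\ba})}{\lr{\ba}_{g,d}}\sim
\begin{cases}
\dfrac{\sqrt{27/\pi}}{d^3}\,|\ba|^{-3/2},&\text{if }g=0;\\[3mm]
\dfrac{d-2}{48\,d^2}\,|\ba|,&\text{if }g=1;\\[3mm]
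\dfrac{v_{g,d}}{(4g-3)!}\Big(\dfrac{|\ba|}{2}\Big)^{4g-3},&\text{if }g\ge2.
\end{cases}$$
\end{mythm}

For hypersurfaces of degree~$a$, the condition $\delta_{g,d}=0$ reads
$$(n-5)(d+1-g)=(a-5)d.$$
Thus, each pair $(g,d)$ determines an infinite sequence of enumerative problems, which includes the problem for the quintic threefold. The case $(g,d,l)=(0,1,1)$ of Theorem~\ref{count_thm} is~\eqref{Zagier_e}. For $g=1$, the condition $\delta_{g,d}=0$ is the Calabi-Yau condition. For example, the number of smooth elliptic curves of degree $d\ge3$ on a general hypersurface of degree~$n$ in $\P^{n-1}$ is asymptotic to $(d-2)\,n^{nd+1}/(48d^2)$.

\begin{mythm}\label{exist_thm}
Fix $g\ge0$ and $d\ge2g+1$. If $|\ba|$ is sufficiently large in terms of $g$, $d$, and~$l$, then $X_{\ba}\subset\P^{n-1}$ contains a smooth connected curve of genus~$g$ and degree~$d$ if and only if $\delta_{g,d}\ge0$.
\end{mythm}

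The necessity in Theorem~\ref{exist_thm} is a dimension count. Rational curves on hypersurfaces of large degree are treated in~\cite{Fu}, with explicit bounds on the degree, so the main content of Theorem~\ref{exist_thm} is the sufficiency in positive genus.

\begin{rmk}
In both theorems, $g$ and $d$ are fixed and $|\ba|$ is large. We make no claim of uniformity in $g$ and~$d$. In particular, the theorems say nothing about a fixed variety, such as the quintic threefold.
\end{rmk}

\subsection{Outline of the paper}

Section~\ref{main_sec} states Theorem~\ref{main_thm}, which concerns arbitrary families of curves, and deduces Theorems~\ref{count_thm} and~\ref{exist_thm} from it. In Section~\ref{equiv_sec}, we write the curve count as a contour integral of a sum over torus-fixed loci. Each summand is the product of an explicit polynomial of hypergeometric type and a rational function. We do not know these rational functions, but they are independent of~$\ba$, and this suffices. In particular, we need no information about the singularities of the Hilbert scheme.

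Theorem~\ref{main_thm} is proved in Section~\ref{pf_sec}. We show that the contour integral concentrates near one point, and then rewrite it as an oscillatory integral which concentrates along the zero set of the moment map of the Chow variety. The second step uses the idea of nonabelian localization, due to Witten~\cite{Wi} and developed in \cite{JK} and~\cite{Pa}; singular quotients are considered from this point of view in~\cite{JKKW}. Our integrals have a varying Gaussian factor and may involve strictly semistable points, so we prove the required estimates directly.

\section{Main Theorem}
\label{main_sec}

Let $s\ge2$. Let $H$ be a closed irreducible $GL_s$-invariant subvariety of the Hilbert scheme of $\P^{s-1}$ whose general point is a smooth connected curve of genus~$g$ and degree~$d$ spanning~$\P^{s-1}$. Put $h=\dim H$. By Zariski's connectedness theorem, every member of $H$ is connected. We choose $a_0\ge1$ so that, for all $C\in H$ and $a\ge a_0$, the restriction map
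$$H^0\big(\cO_{\P^{s-1}}(a)\big)\lra H^0\big(\cO_C(a)\big)$$
is onto and $H^1(\cO_C(a))=0$. The spaces $H^0(\cO_C(a))$ then form a vector bundle $V_a$ of rank $ad+1-g$ over~$H$.

Denote by $\fC$ the projective variety of the Chow forms of the members of~$H$. It is birational to~$H$. A curve is \textsf{Chow stable}, \textsf{semistable}, or \textsf{unstable} if its Chow form is so for the action of~$SL_s$; stability includes the finiteness of the stabilizer. If $\fC$ has semistable points, let
$$\fQ\equiv\fC/\!\!/SL_s,\qquad q\equiv\dim\fQ,\qquad v\equiv\int_{\fQ}\La^q,$$
where $\La$ is the ample rational class induced by $\cO_{\fC}(1)$.

Fix a smooth projective variety $M$ with an equivariant birational morphism to~$H$. Let $\kappa$ be the pull-back to $M$ of the $SL_s$-equivariant first Chern class of $\cO_{\fC}(1)$. If $\fQ\ne\emptyset$, we also require that the rational map to $\fQ$ extends to a morphism $f\colon M\lra\fQ$ and
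\begin{equation}\label{kappa_e}
\kappa=f^*\La+\sum_i c_i[D_i],
\end{equation}
with $c_i\in\Q$ and with smooth invariant divisors $D_i$ lying over the unstable locus. This is achieved by an equivariant resolution~\cite{Ko} of the base ideal of the invariants of a sufficiently divisible degree. We write $\La$ for $f^*\La$.

For $n\ge s$, let $\cH_n\lra G(s,n)$ be the bundle with fiber $M$ associated with the tautological bundle $S$ of the Grassmannian. Put
$$m\equiv n-s,\qquad R\equiv\sum_{k=1}^l(a_kd+1-g),\qquad \delta\equiv sm+h-R.$$
The bundles $V_{a_k}$ induce a bundle $V_{\ba}=\bigoplus_kV_{a_k}$ of rank $R$ over~$\cH_n$. It is generated by the sections coming from the tuples of polynomials of degrees~$a_k$. By Bertini's theorem, the section defined by $X_{\ba}$ has a zero scheme which is either empty or smooth of pure dimension~$\delta$. Furthermore, no component of it lies in a given proper closed subset of~$\cH_n$. For $\delta\ge0$, define
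\begin{equation}\label{Ndfn_e}
\cN(H;\ba)\equiv\frac{1}{s^{\delta}\lr{\ba}_{g,d}}\int_{\cH_n}c_1(S^*)^{\delta}\,e(V_{\ba}).
\end{equation}
The map from $\cH_n$ to the Hilbert scheme of $\P^{n-1}$ is injective on a dense open subset. If $\delta=0$, the integral in~\eqref{Ndfn_e} is thus the number of curves on $X_{\ba}$ which are projectively equivalent to members of~$H$.

\begin{mythm}\label{main_thm}
Fix $H$ and $\delta\ge0$, and let $|\ba|\to\infty$ through the pairs $(n,\ba)$ with this value of~$\delta$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item If the general member of $H$ is Chow stable and its stabilizer in $PGL_s$ has order~$\iota$, then
$$\cN(H;\ba)\sim\frac{v}{\iota\,q!}\Big(\frac{|\ba|}{2}\Big)^{q}.$$
\item If $H$ is the closure of the family of rational normal curves of degree $d=s-1$, then
$$\cN(H;\ba)\sim\frac{\sqrt{27/\pi}}{d^3}\,|\ba|^{-3/2}.$$
\item If the general member of $H$ is Chow unstable, then $\cN(H;\ba)=O(|\ba|^{-N})$ for every~$N$.
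\end{enumerate}
\end{mythm}

Part~(1) also applies outside of the range $d\ge2g+1$, for example to the plane curves of every degree $d\ge3$.

We now deduce Theorems~\ref{count_thm} and~\ref{exist_thm}. Suppose $d\ge2g+1$ and $s=d+1-g$. Let $H$ be the closure of the irreducible family of smooth linearly normal curves of genus~$g$ and degree~$d$. Then $h=s^2+4g-4$ and $\delta=\delta_{g,d}$. Any smooth connected curve of genus~$g$ and degree~$d$ lies in a $\P^{s-1}$ and is embedded by $s$ sections of a line bundle with $h^0=s$. Deforming these sections to a basis shows that the curve belongs to~$H$. Thus, $X_{\ba}$ contains no such curve if $\delta<0$ and $n\ge s$, and
$$N_{g,d}(X_{\ba})=\lr{\ba}_{g,d}\,\cN(H;\ba)\qquad\text{if }\delta=0.$$
By \cite[Theorem~4.15]{Mu}, a smooth curve of genus $g\ge1$ embedded by a complete linear system of degree $d\ge2g+1$ is Chow stable. So one of the first two parts of Theorem~\ref{main_thm} applies.

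Given $\ba$, the smallest $n$ with $\delta\ge0$ satisfies $\delta<s$. For this~$n$, the number $\cN(H;\ba)$ is positive if $|\ba|$ is large, and so $X_{\ba}$ contains a smooth member of the family. This property passes to all larger~$n$ by taking linear sections. For the same reason, its failure for $n=s$ implies its failure for $n<s$. This gives Theorem~\ref{exist_thm}.

The $g=0$ case of Theorem~\ref{count_thm} is part~(2). If $g\ge2$, then $q=4g-3$ and $\iota=1$; for $g=2$, note that the hyperelliptic involution fixes only finitely many line bundles of degree~$d$. If $g=1$, then $q=1$ and $\iota=2d^2$, since the stabilizer is generated by an inversion and the $d$-torsion translations. Theorem~\ref{count_thm} now follows from part~(1) and the next lemma.

\begin{lmm}\label{ell_lmm}
For the family of elliptic normal curves of degree $d\ge3$, $v=(d-2)/12$.
\end{lmm}

\begin{proof}
Let $\pi\colon E\lra\P^1$ be a rational elliptic surface with a section~$\sigma$ and with 12 irreducible nodal fibers. Thus, $\sigma^2=-1$ and the $j$-invariant has degree~12. We embed the fibers by $\cO(d\sigma)$. Filtering by the order of the pole along~$\sigma$ gives
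$$\deg\pi_*\cO(b\sigma)=1-b(b+1)/2\qquad\forall\,b\ge1.$$
The degree of the $SL_d$-equivariant class $c_1(V_a)$ on this family is thus
$$\deg\pi_*\cO(ad\sigma)-\frac{a\cdot ad}{d}\deg\pi_*\cO(d\sigma)=\frac{d-2}{2}\,a^2+O(a).$$
By Lemma~\ref{Phi_lmm} below, $\kappa=\lim 2a^{-2}c_1(V_a)$, so $\kappa$ has degree $d-2$ on the family.

A nodal fiber is parametrized by $\zeta\mapsto[\zeta^d+(-1)^d,\zeta,\ldots,\zeta^{d-1}]$. Multiply the $i$-th coordinate by $c^{\,i(i-d)}$, for $i=0,\ldots,d-1$, and let $c\to0$. The substitution $\zeta=c^{\,d-2i-1}\zeta'$ shows that the limit cycle contains the line joining the coordinate points $i$ and $i+1$ modulo~$d$. So this cycle is the coordinate $d$-gon. Its Chow form is fixed by the diagonal torus of~$SL_d$. It is thus a zero of the moment map and is semistable. Since semistability is an open invariant condition, all fibers of $\pi$ are semistable.

It follows that $\La$ has degree $d-2$ on the family. Two elliptic normal curves are projectively equivalent if and only if they are isomorphic. So the induced map $\P^1\lra\fQ$ has degree~12.
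\end{proof}

\section{Equivariant Setting}
\label{equiv_sec}

From now on, $t\equiv|\ba|$. Unless stated otherwise, constants may depend on $M$, $l$, and~$\delta$, but not on~$\ba$. In particular,
\begin{equation}\label{Rm_e}
R=td+O(1),\qquad m=td/s+O(1).
\end{equation}
We let $GL_s$ act on the linear forms on $\P^{s-1}$ by the standard representation. Thus, its diagonal torus~$T$ acts on the coordinates $z_1,\ldots,z_s$ with weights $x_1,\ldots,x_s$. Let $K=PU(s)$, and let $\T\subset K$ be the diagonal maximal torus.

\subsection{A contour integral and the fixed loci}

The equivariant integral
$$p\equiv\frac{1}{\lr{\ba}_{g,d}}\int_Me(V_{\ba})$$
is a symmetric polynomial in $x$ of degree $R-h$. We also view it as a conjugation-invariant polynomial in a matrix. The integral over $G(s,n)$ of a symmetric polynomial in the Chern roots of $S^*$ is the coefficient of $\det^m$ in its expansion in Schur polynomials. By the orthogonality of characters and the Weyl integration formula,
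\begin{equation}\label{Weyl_e}\begin{split}
\cN(H;\ba)&=\int_K\Big(\frac{\tr U}{s}\Big)^{\delta}\frac{p(U)}{(\det U)^m}\,\nd U\\
&=\frac1{s!}\int_{\T}\Big(\frac{x_1+\ldots+x_s}{s}\Big)^{\delta}\frac{p(x)}{(x_1\cdots x_s)^m}\prod_{i\ne j}\Big(1-\frac{x_i}{x_j}\Big)\,\nd x.
\end{split}\end{equation}
Both integrands are homogeneous of degree~0, and both Haar measures have total mass~1.

A component $F$ of $M^T$ maps to a point of $H$ given by a monomial ideal. The fundamental cycle of this curve is a sum of $d$ coordinate lines. We record it by a graph $\Ga_F$ with $d$ edges, with one edge $ij$ for each occurrence of the line with coordinates $z_i,z_j$. The vertices of $\Ga_F$ are the endpoints of these edges. This graph is connected, because the curve is.

The restriction of $V_a$ to $F$ has a basis consisting of the degree~$a$ monomials $z^{\beta}$ which are not in the ideal. Let $W_F$ be the collection of the points $\beta/a_k$ of the standard simplex obtained in this way for $a=a_1,\ldots,a_l$. By the localization theorem of~\cite{AB},
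\begin{equation}\label{loc_e}
p(x)=\sum_Fr_F(x)P_F(x),\qquad P_F(x)\equiv\prod_{w\in W_F}w\cdot x,\qquad r_F\equiv\int_F\frac1{e(N_F)},
\end{equation}
where $N_F$ is the normal bundle of~$F$. The rational functions $r_F$ do not depend on~$\ba$. They have a common denominator~$\ell$, which is a product of $b$ weights of the bundles~$N_F$, for some~$b$. Since the scalars act trivially on~$M$, these weights vanish at $(1,\ldots,1)$.

\begin{lmm}\label{Riem_lmm}
Let $e_1,\ldots,e_s$ be the vertices of the standard simplex. For every Lipschitz function $\psi$ on the simplex,
\begin{equation}\label{Riem_e}
\sum_{w\in W_F}\psi(w)=t\sum_{ij\in\Ga_F}\int_0^1\psi\big(\tau e_i+(1-\tau)e_j\big)\nd\tau+O\big(\sup|\psi|+\textnormal{Lip}\,\psi\big).
\end{equation}
If $x$ lies in a fixed bounded subset of $\C^s$, $|x_i|=1$ for every vertex $i$ of $\Ga_F$, and $|x'-x|\le1/t$, then
\begin{equation}\label{PF_e}
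|P_F(x')|\le C\exp\Big(-\frac{t}{12}\sum_{ij\in\Ga_F}|x_i-x_j|^2\Big).
\end{equation}
\end{lmm}

\begin{proof}
Let $c$ exceed all exponents in a set of monomial generators of the ideal. Whether $z^{\beta}$ lies in the ideal depends only on the numbers $\min(\beta_i,c)$. Since the Hilbert function grows linearly, a monomial outside of the ideal has at most two exponents $\beta_i\ge c$. In each degree, there are $O(1)$ such monomials with at most one. The remaining monomials form strings, along which two exponents $\beta_i,\beta_j\ge c$ vary and the others are fixed and bounded. In large degree, the number of strings for the pair $ij$ is the multiplicity of the corresponding line. The sum over a string in degree~$a_k$ is $a_k$ times a Riemann sum for the integral in~\eqref{Riem_e}, up to the stated error. This gives~\eqref{Riem_e}.

For the second claim, note that $|w\cdot x'|\le\exp(|w\cdot x|-1+1/t)$. If $|x_i|=|x_j|=1$, then
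$$|\tau x_i+(1-\tau)x_j|-1\le-\tfrac12\tau(1-\tau)|x_i-x_j|^2.$$
So \eqref{PF_e} follows from~\eqref{Riem_e} with $\psi(w)=|w\cdot x|-1$.
\end{proof}

The following standard inequality bounds a holomorphic sum of terms of~\eqref{loc_e} in spite of the poles of the individual terms. It applies equally on the subspace $\sum x_i=0$.

\begin{lmm}\label{div_lmm}
If $\psi$ is holomorphic near the closed ball of radius $1/t$ around~$x$, then $|\psi(x)|$ is at most $Ct^b$ times the maximum of $|\ell\psi|$ on this ball.
\end{lmm}

\begin{proof}
Fix a unit vector $u$ with $\ell(u)\ne0$ and write $\ell(x+\zeta u)=\ell(u)\prod_i(\zeta-\zeta_i)$. For $|\zeta|=1/t$, we have $|\zeta-\zeta_i|=|t^{-1}-t\bar\zeta_i\zeta|$. Apply the maximum principle to $\psi(x+\zeta u)\prod_i(t^{-1}-t\bar\zeta_i\zeta)$.
\end{proof}

\subsection{Equivariant forms}
\label{forms_subs}

We identify the Lie algebra $\fk$ of $K$ with the traceless Hermitian matrices~$A$, with the exponential map $A\mapsto e^{\I A}$ and the inner product $\lr{A,A'}=\tr AA'$. Let $A_M$ be the vector field on $M$ generated by~$A$. We use the Cartan model for $H_K^*(M;\R)$; see \cite[Chapter~7]{BGV}. It is normalized so that an equivariant first Chern class restricts at a fixed point to the corresponding weight. An equivariant form $\alpha$ is a polynomial in~$A$ and so can be evaluated at any complex traceless matrix~$Y$. Its 0-form part at $z\in M$ is denoted by $\alpha^{[0]}(z,Y)$. If $\alpha$ is closed, $\int_Me^{\alpha}(Y)$ is an entire invariant function of $Y$ which depends only on the class of~$\alpha$.

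We represent $\kappa$ by $\omega+\lr{\mu,Y}$, where $\omega$ and $\mu\colon M\lra\fk$ are the pull-backs of the Fubini-Study form and of its moment map. In our normalization, $\iota_{A_M}\omega=\pm\nd\lr{\mu,A}/2\pi$. We use the Kempf-Ness theorem in the following form; see \cite{KN} and~\cite{Ki}. An orbit in $\fC$ contains a zero of the moment map if and only if it is a closed orbit in the semistable locus. In this case, these zeros form one $K$-orbit, and the stabilizer of such a zero in $PGL_s$ is the complexification of its stabilizer in~$K$.

For $j\ge1$, define
$$\Phi_j\equiv\frac{(-1)^{j-1}}{j}\Big(j!\sum_{k=1}^la_k^{-j}\ch_j(V_{a_k})-m\tr Y^j\Big)\in H_K^{2j}(M;\R).$$
If $Y=\textnormal{diag}(y)$ is small and $1+y\equiv(1+y_1,\ldots,1+y_s)$, then
\begin{equation}\label{log_e}
\frac{P_F(1+y)}{\prod_i(1+y_i)^m}=\exp\sum_{j=1}^{\infty}\Phi_j|_F,\qquad
\Phi_j|_F=\frac{(-1)^{j-1}}{j}\Big(\sum_{w\in W_F}(w\cdot y)^j-m\sum_{i=1}^sy_i^j\Big).
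\end{equation}

\begin{lmm}\label{Phi_lmm}
There are classes $\phi_j\in H_K^{2j}(M;\R)$, independent of $l$ and $\ba$, such that $\Phi_j-t\phi_j$ is bounded. Furthermore, $\phi_1=\kappa/2$ and
\begin{equation}\label{phi_e}
\kappa|_F=\sum_{ij\in\Ga_F}(y_i+y_j),\qquad
\phi_2|_F=\frac{d}{2s}\sum_{i=1}^sy_i^2-\frac12\sum_{ij\in\Ga_F}\int_0^1\big(\tau y_i+(1-\tau)y_j\big)^2\nd\tau.
\end{equation}
\end{lmm}

\begin{proof}
Since $M$ is smooth and projective, the restriction to $M^T$ is injective on the finite-dimensional space $H_K^{2j}(M;\R)$. The existence of $\phi_j$ and the second identity in~\eqref{phi_e} thus follow from \eqref{log_e}, \eqref{Riem_e}, and~\eqref{Rm_e}. The Chow form of a sum of lines is the product of their Chow forms, and the Pl\"ucker bundle has weight $y_i+y_j$ at the line~$ij$. This gives the first identity in~\eqref{phi_e}. By~\eqref{Riem_e}, its right-hand side is $2\phi_1|_F$.
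\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{pf_sec}

\subsection{Summary}

Let $L\ge1$ and $J\ge2$ be constants, to be chosen in Proposition~\ref{red_prp}. Put
$$\ep\equiv L\sqrt{\frac{\log t}{t}},\qquad \eta\equiv\frac1{4(h+1)},\qquad \la_0\equiv t^{1/2+\eta},\qquad
\Psi\equiv\sum_{j=1}^J\Phi_j-\frac t2\,\kappa.$$
Let $\chi(A)=\chi_0(|A|/\ep)$, where $\chi_0$ is a fixed smooth cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For $A\in\fk$ small, define $Y(A)$ and $\jmath(A)$ by
$$Y(A)\equiv\frac{s\,e^{\I A}}{\tr e^{\I A}}-1=\I A+O(|A|^2),\qquad \nd U=\frac{\jmath(A)\,\nd A}{\vol K}\quad\text{for }U=e^{\I A}.$$
In particular, $Y(A)$ is traceless and $\jmath(0)=1$. If $Z\subset M$ is a smooth closed invariant subvariety, $\alpha$ is a polynomial in~$\La$, and $\la\in\R$, let
\begin{equation}\label{br_e}
\lr{\alpha}_{Z,\la}\equiv\frac1{\vol K}\int_{\fk}\chi(A)\,\jmath(A)\int_Z\big(\alpha\,e^{\la\kappa+\Psi}\big)\big(Y(A)\big)\,\nd A.
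\end{equation}

This number depends only on the classes involved. To estimate it, we represent $\kappa$ as in Section~\ref{forms_subs}. We represent $\La$ by the pull-back of a form from a projective space containing~$\fQ$; this form does not depend on~$Y$. In
$$\Psi=t\sum_{j=2}^J\phi_j+\sum_{j=1}^J(\Phi_j-t\phi_j),$$
we represent each $\phi_j$ by a fixed closed form of degree~$2j$. We represent each $\Phi_j-t\phi_j$ by a closed form of degree~$2j$ lying in a bounded subset of a fixed finite-dimensional space. Different choices are used in different lemmas.

\begin{prp}\label{red_prp}
For every $N$, there exist $L$ and $J$ such that $\cN(H;\ba)=\lr{1}_{M,t/2}+O(t^{-N})$.
\end{prp}

In the remaining statements, $L$ and $J$ are fixed and the constants may depend on them. We write $O(t^{-\infty})$ for a quantity which is $O(t^{-N})$ for every~$N$.

\begin{lmm}\label{osc_lmm}
Suppose the coefficients of $\alpha$ are bounded by a fixed power of~$t$. The differential form on $Z$ obtained by integrating over $A$ first in~\eqref{br_e} is $O(t^{-\infty})$, uniformly for $\la_0\le\la\le t/2$ and on each compact subset of $Z-\mu^{-1}(0)$.
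\end{lmm}

In case~(3) of Theorem~\ref{main_thm}, every point of $\fC$ is unstable and $\mu$ has no zeros. This case thus follows from Proposition~\ref{red_prp} and Lemma~\ref{osc_lmm}.

We now consider cases~(1) and~(2). In case~(1), the general fiber of the quotient map is a single stable orbit. In case~(2), some rational normal curve is preserved by an irreducible unitary action of $SU(2)$. By Schur's lemma, it is a zero of~$\mu$. Its orbit is therefore closed and dense in the semistable locus, and so equals this locus. Let $\gamma$ be the dimension of the general stabilizer; it is 0 in case~(1) and 3 in case~(2). In both cases,
\begin{equation}\label{dim_e}
h-(s^2-1)=q-\gamma.
\end{equation}

\begin{lmm}\label{low_lmm}
If $0\le i\le q$, then $\lr{\La^i}_{M,\la_0}=O\big(t^{(q-i-\gamma)/2+1/3}\big)$.
\end{lmm}

\begin{lmm}\label{orbit_lmm}
If $Z$ is a general fiber of $f$, then $\lr{1}_{Z,\la_0}\sim1/\iota$ in case~(1) and
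$$\lr{1}_{Z,\la_0}\sim\sqrt{27/\pi}\;d^{-3}t^{-3/2}$$
in case~(2).
\end{lmm}

These statements imply Theorem~\ref{main_thm} as follows. Take $N=2$ in Proposition~\ref{red_prp} and put $\la_1=t/2-\la_0$. By~\eqref{kappa_e},
$$e^{\la_1\kappa}-e^{\la_1\La}=\sum_ic_i[D_i]\int_0^{\la_1}e^{\tau\kappa+(\la_1-\tau)\La}\,\nd\tau.$$
Therefore,
$$\lr{1}_{M,t/2}-\lr{e^{\la_1\La}}_{M,\la_0}=\sum_ic_i\int_0^{\la_1}\big\langle e^{(\la_1-\tau)\La}\big\rangle_{D_i,\la_0+\tau}\,\nd\tau.$$
Since $\La^{q+1}=0$ and $\mu$ does not vanish on~$D_i$, the right-hand side is $O(t^{-\infty})$ by Lemma~\ref{osc_lmm}. Since $\La^q=v[Z]$, we obtain
$$\cN(H;\ba)=\frac{v\,\la_1^q}{q!}\lr{1}_{Z,\la_0}+\sum_{i=0}^{q-1}\frac{\la_1^i}{i!}\lr{\La^i}_{M,\la_0}+O(t^{-2}).$$
By Lemma~\ref{low_lmm}, the sum over $i$ is $O(t^{q-\gamma/2-1/6})$. Since $\la_1\sim t/2$, Lemma~\ref{orbit_lmm} now gives parts~(1) and~(2) of Theorem~\ref{main_thm}; in the latter case, $q=0$ and $v=1$.

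\subsection{Proof of Proposition~\ref{red_prp}}

We view $\chi$ as a class function on $K$ supported near the identity. We first show that the contribution of $1-\chi$ to the second integral in~\eqref{Weyl_e} is $O(t^{-N})$ if $L$ is large.

Let $\rho(x)$ be the distance from $x\in\T$ to the identity, and let $\widehat\T$ be the real oriented blowup of $\T$ at the identity. A point of $\widehat\T$ determines a vector $\xi\in\C^s$ whose coordinates are not all equal. For an interior point, $\xi$ is a representative in $(S^1)^s$. For a boundary point, $\xi\in\R^s$ is the corresponding tangent direction. On a small neighborhood $\mathcal U$ of this point,
\begin{equation}\label{nbhd_e}
|\alpha(x)|\ge c\,\rho(x)\quad\text{if }\alpha(\xi)\ne0,\qquad\quad |x_i-x_j|\ge c\,\rho(x)\quad\text{if }\xi_i\ne\xi_j,
\end{equation}
for some $c>0$; here $\alpha$ runs over the weights of the bundles~$N_F$. Since $\widehat\T$ is compact, a fixed smooth partition of unity on it splits $1-\chi$ into finitely many functions~$\psi$, each supported in a set $\mathcal U\cap\{\rho\ge\ep\}$. The derivatives of order~$i$ of $\psi$ on $\T$ are $O(\ep^{-i})$.

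Fix such $\xi$ and $\psi$. Let $T_{\xi}\subset T$ be the smallest subtorus whose Lie algebra contains~$\xi$. For a component $Z$ of its fixed locus in~$M$, put
$$p_Z\equiv\sum_{F\subset Z}r_FP_F=\frac1{\lr{\ba}_{g,d}}\int_Z\frac{e(V_{\ba})}{e(N_Z)}.$$
The class $e(N_Z)$ is invertible once the weights of $N_Z$ at the $T$-fixed points are inverted. So $p_Z$ has poles only along hyperplanes $\alpha=0$ with $\alpha(\xi)\ne0$. By~\eqref{nbhd_e}, it is holomorphic within the distance $c'\ep$ from the support of~$\psi$, for some $c'>0$. Denote by $\cJ_Z$ the second integrand in~\eqref{Weyl_e} with $p$ replaced by~$p_Z$.

The weights of $T_{\xi}$ on $V_a$ are constant along~$Z$. Letting $a\to\infty$ in~\eqref{Riem_e}, we see that the sum over $ij\in\Ga_F$ of the uniform probability measures on the segments $[\xi_i,\xi_j]$ is the same for all $F\subset Z$. There are two cases.

\smallskip\noindent
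\emph{Case 1: this measure is not supported at one point.} Since the graphs are connected, each $\Ga_F$ with $F\subset Z$ has an edge $ij$ with $\xi_i\ne\xi_j$. By \eqref{PF_e}, \eqref{nbhd_e}, and Lemma~\ref{div_lmm},
$$|p_Z|\le Ct^be^{-c^2t\ep^2/12}=Ct^{\,b-c^2L^2/12}$$
on the support of~$\psi$. This is $O(t^{-N})$ if $L$ is large.

\smallskip\noindent
\emph{Case 2: this measure is supported at a point $\xi_*$.} All graphs $\Ga_F$ with $F\subset Z$ then have their vertices in the proper subset $I=\{i\colon\xi_i=\xi_*\}$. Let $x(u)$ be obtained from $x$ by multiplying the coordinates outside of $I$ by~$e^{\I u}$. Denote by $\partial$ the generator of this flow, and put $\nu=m(s-|I|)$. By \eqref{PF_e} and Lemma~\ref{div_lmm}, the function
$$u\lra e^{\I\nu u}\cJ_Z\big(x(u)\big)$$
is holomorphic and $O(t^b)$ on a complex disk of radius comparable to~$\ep$, for every $x$ in the support of~$\psi$. With $\cL=1+\partial/(\I\nu)$, the Cauchy estimates thus give $\cL^i\cJ_Z=O(t^b(t\ep)^{-i})$. Integration by parts gives
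$$\int_{\T}\psi\,\cJ_Z=\int_{\T}\psi\,\cL\cJ_Z+\frac1{\I\nu}\int_{\T}(\partial\psi)\,\cJ_Z.$$
Iterating this identity $i$ times, we find that its left-hand side is $O(t^b(t\ep)^{-i})$. So it is $O(t^{-\infty})$.

\smallskip
By the two cases and by homogeneity,
\begin{equation}\label{local_e}
\cN(H;\ba)=\frac1{\vol K}\int_{\fk}\chi(A)\,\jmath(A)\,\frac{p(1+Y(A))}{\det(1+Y(A))^m}\,\nd A+O(t^{-N}).
\end{equation}
It remains to replace the last fraction by $\int_M\exp(\Phi_1+\ldots+\Phi_J)$. Since both functions are invariant, we can assume that $A$ is diagonal and $|A|\le2\ep$.

The left-hand side of the first identity in~\eqref{log_e} is bounded at $y=Y(A)$, because $|P_F|\le1$ on $(S^1)^s$ and $sm-R=\delta-h$ is fixed. Its logarithm has gradient $O(t)$, so it remains bounded within the distance $1/t$. Dropping the terms with $j>J$ therefore changes it by $O(t\ep^{J+1})$ on this ball. Since $r_F(1+y)=r_F(y)$, the localization theorem and Lemma~\ref{div_lmm} show that the replacement changes~\eqref{local_e} by $O(t^{b+1}\ep^{J+1})$. This is $O(t^{-N})$ if $J$ is large.\qed

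\subsection{Proofs of Lemmas~\ref{osc_lmm} and~\ref{low_lmm}}

\begin{proof}[Proof of Lemma~\ref{osc_lmm}]
At a point $z\in Z$, the 0-form part of the exponent in~\eqref{br_e} is
$$\I\la\lr{\mu(z),A}+G(A),\qquad G(A)\equiv\la\lr{\mu(z),Y(A)-\I A}+\Psi^{[0]}\big(z,Y(A)\big).$$
For $|A|\le2\ep$, we have $G=O(t\ep^2)=O(\log t)$. Its first derivatives are $O(t\ep)$, and its higher derivatives are~$O(t)$. The parts of the exponent of positive form degree are nilpotent and are $O(t)$ together with all of their derivatives in~$A$. Since $t\le(t\ep)^2$ and $\ep^{-1}\le t\ep$, the integrand is thus $e^{\I\la\lr{\mu(z),A}}$ times a compactly supported amplitude whose derivatives of order~$i$ are $O(t^C(t\ep)^i)$, with $C$ independent of~$i$. Each integration by parts in the direction of $\mu(z)$ gains a factor of $t\ep/\la\le Lt^{-\eta}\sqrt{\log t}$.
\end{proof}

The proof of Lemma~\ref{low_lmm} requires a better bound on $e^G$ near $\mu^{-1}(0)$. It comes from the following observation.

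\begin{lmm}\label{pos_lmm}
If $z\in M$, $A\in\fk$, $\mu(z)=0$, and $A_M(z)=0$, then $\phi_2^{[0]}(z,A)\ge0$.
\end{lmm}

\begin{proof}
We can assume that $A=\textnormal{diag}(y)$. Let $y'$ be the traceless part of $(y_1^2,\ldots,y_s^2)$. The diagonal part of $\mu(z)$ is a convex combination of the weights of $\cO(1)$ at the nonzero weight components of the Chow form of~$z$. Since it vanishes, some vertex of the convex hull of these weights is nonpositive on~$y'$. Flowing $z$ by a generic one-parameter subgroup of $T$ which selects this vertex, we reach a fixed component $F$ with $\kappa|_F(y')\le0$. By~\eqref{phi_e}, this means that
$$\sum_{ij\in\Ga_F}\frac{y_i^2+y_j^2}{2}\le\frac ds\sum_{i=1}^sy_i^2.$$
By convexity, $\int_0^1(\tau y_i+(1-\tau)y_j)^2\nd\tau\le(y_i^2+y_j^2)/2$. So $\phi_2|_F(y)\ge0$ by~\eqref{phi_e}. The flow stays in the zero set of~$A_M$. On this set, the 0-form part at $A$ of a closed equivariant form is locally constant. Thus, $\phi_2^{[0]}(z,A)=\phi_2|_F(y)$.
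\end{proof}

\begin{proof}[Proof of Lemma~\ref{low_lmm}]
As in the proof of the localization formula in \cite[Section~7.2]{BGV}, consider the 1-form dual to $A_M$ with respect to an invariant metric. Its equivariant differential is an exact form of degree~4 whose 0-form part is a nonzero real multiple of $|A_M|^2$. We add a large multiple of it, with the appropriate sign, to the representative of~$\phi_2$. By Lemma~\ref{pos_lmm} and compactness, we can thus arrange that
$$\phi_2^{[0]}(z,A)\ge-\frac{\eta}{4L^2}\,|A|^2\qquad\forall\,A\in\fk$$
for all $z$ in a neighborhood of $\mu^{-1}(0)$. By Lemma~\ref{osc_lmm}, the complement of this neighborhood contributes $O(t^{-\infty})$.

For $|A|\le2\ep$, the 0-form part of the exponent in~\eqref{br_e} with $\la=\la_0$ is
\begin{equation}\label{exp_e}
\I\la_0\lr{\mu(z),A}-t\,\phi_2^{[0]}(z,A)+O\big(\la_0\ep^2+t\ep^3+\ep\big).
\end{equation}
The last term tends to~0. So the exponential of~\eqref{exp_e} is $O(t^{\eta})$ on the neighborhood. The 2-form part of the exponent is $O(\la_0+t\ep)=O(\la_0)$. For $j\ge2$, the $2j$-form part is $O(t)=O(\la_0^j)$. The top-degree part of the integrand is therefore $O(t^{\eta}\la_0^{h-i})$, and
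$$\lr{\La^i}_{M,\la_0}=O\big(\ep^{s^2-1}t^{\eta}\la_0^{h-i}\big).$$
The claim follows from \eqref{dim_e} and $(h+1)\eta=1/4$.
\end{proof}

\subsection{Proof of Lemma~\ref{orbit_lmm}}

A general fiber $Z$ of $f$ is smooth. Its part over the semistable locus is a single orbit, which is embedded in~$\fC$. In particular, $\omega$ is a K\"ahler form on this orbit. By the Kempf-Ness theorem, $Z\cap\mu^{-1}(0)$ is one orbit $Kz_0\approx K/K_0$. It is isotropic and of half the real dimension of~$Z$, and so is Lagrangian. Let $\fk=\fk_0\oplus\fm$ be the orthogonal decomposition determined by~$K_0$. Put $r=\dim\fm$ and write $A=A_0+A_{\fm}$.

By the equivariant Lagrangian neighborhood theorem \cite{We}, a neighborhood of $Kz_0$ in $Z$ is identified with a neighborhood of the zero section of $T^*(K/K_0)=K\times_{K_0}\fm$. Under this identification,
$$\mu([U,\xi])=U\xi U^{-1},$$
the fibers are Lagrangian, and $\omega^r/r!$ is $(2\pi)^{-r}$ times the product of the Riemannian measures on $K/K_0$ and on~$\fm$.

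This neighborhood retracts equivariantly onto $K/K_0$. After subtracting exact forms, we can thus assume that the representatives of $\phi_j$ and $\Phi_j-t\phi_j$ on $Z$ are pulled back from $K/K_0$ near the zero section. Each factor of $\omega$ contains at most one differential along the fibers. So the top-degree part of $e^{\la_0\omega+\Psi}$ there is $e^{\Psi^{[0]}}\la_0^r\omega^r/r!$.

Let $\beta$ be a smooth $K_0$-invariant function on $\fm$ which has small support and equals 1 near~0. By Lemma~\ref{osc_lmm} and $K$-invariance,
\begin{equation}\label{orbit_e}
\lr{1}_{Z,\la_0}=\frac{(\la_0/2\pi)^r}{\vol K_0}\int_{\fk}\chi(A)\,\jmath(A)\,e^{\Psi^{[0]}(z_0,Y(A))}
\int_{\fm}\beta(\xi)\,e^{\la_0\lr{\xi,Y(A)}}\,\nd\xi\,\nd A+O(t^{-\infty}).
\end{equation}
Here the volume of a finite group is its order. Since $\la_0|Y(A)-\I A|=O(\la_0\ep^2)$ tends to~0, the inner integral equals
$$\widehat\beta(\la_0A_{\fm})+o\big((1+\la_0|A_{\fm}|)^{-N}\big),\qquad\text{where}\quad\widehat\beta(A')\equiv\int_{\fm}\beta(\xi)e^{\I\lr{\xi,A'}}\nd\xi,$$
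uniformly for $|A|\le2\ep$ and for every~$N$. The other factors in~\eqref{orbit_e} are bounded by a fixed power of~$t$. So the region $|A_{\fm}|\ge t^{-(1+\eta)/2}$ contributes $O(t^{-\infty})$. On the rest of the support of~$\chi$,
$$\jmath(A)=1+o(1),\qquad\Psi^{[0]}\big(z_0,Y(A)\big)=-tB(A_0)+o(1),$$
where $B$ is the restriction of $\phi_2^{[0]}(z_0,\cdot)$ to~$\fk_0$. We check below that $B$ is positive definite. Since $t\ep^2\to\infty$ and $(2\pi)^{-r}\int_{\fm}\widehat\beta=\beta(0)=1$, it follows that
\begin{equation}\label{Gauss_e}
\lr{1}_{Z,\la_0}\sim\frac{t^{-\gamma/2}}{\vol K_0}\int_{\fk_0}e^{-B(A_0)}\,\nd A_0.
\end{equation}

In case~(1), $\fk_0=0$ and $K_0$ has order~$\iota$. So the right-hand side of~\eqref{Gauss_e} is~$1/\iota$.

In case~(2), $K_0=SO(3)$. The generator $A_0$ of the rotation by the angle~$\theta$ acts on the fiber $H^0(\cO_{\P^1}(ad))$ of $V_a$ with the weights $j\theta$, where $j=-ad/2,\,1-ad/2,\ldots,ad/2$. The sum of their squares is $\theta^2ad(ad+1)(ad+2)/12$; for $a=1$, this is $\tr A_0^2$. By the definition of $\phi_2$ and~\eqref{Rm_e},
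$$B(A_0)=\frac12\Big(\frac{d}{d+1}\cdot\frac{d(d+1)(d+2)}{12}-\frac{d^3}{12}\Big)\theta^2=\frac{d^2\theta^2}{12}.$$
In particular, $B$ is positive definite. With respect to the normalized Haar measure on $SO(3)$, the rotation angle has the density $(1-\cos\theta)/\pi$ on $[0,\pi]$. The measure $\nd A_0/\vol K_0$ therefore induces the density $\theta^2/2\pi$ on $[0,\infty)$. The right-hand side of~\eqref{Gauss_e} is thus
$$\frac{t^{-3/2}}{2\pi}\int_0^{\infty}\theta^2e^{-d^2\theta^2/12}\,\nd\theta=\sqrt{27/\pi}\;d^{-3}t^{-3/2}.$$
This completes the proofs of Lemma~\ref{orbit_lmm} and Theorem~\ref{main_thm}.\qed

\end{document}
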